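\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\fh{\mathfrak{h}}
\def\fv{\mathfrak{v}}
\def\ff{\mathfrak{f}}
\def\one{\mathbf{1}}
\def\dk{\frac{dk}{(2\pi)^3}}
\DeclareMathOperator{\dv}{div}

\title{The Lee-Huang-Yang term in the ground state energy of a dilute Bose gas with three-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a three-dimensional Bose gas in the thermodynamic limit, interacting through a bounded, repulsive three-body potential of finite range. We determine its ground state energy per unit volume up to errors $o(\rho^5)$ at low density $\rho$. The second term, of order $\rho^4$, confirms a conjecture of Nam, Ricaud and Triay. The third term is the sum of a five-body scattering contribution and a universal Lee-Huang-Yang contribution. The proof factors the wave function into a Jastrow factor, containing the correlations of up to five particles below the healing length, and a second factor, which carries the Bogoliubov correlations. The factorization yields both the upper and the lower bound.
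\end{abstract}

\section{Introduction and main result}

For bosons with a repulsive pair interaction of scattering length $\mathfrak a$, the formula of Lee, Huang and Yang \cite{LHY} gives the ground state energy per unit volume at low density $\rho$ as
\begin{equation}\label{eq:LHY}
4\pi\mathfrak a\rho^2+\frac{512\sqrt\pi}{15}(\rho\mathfrak a)^{5/2}+o(\rho^{5/2}).
\end{equation}
This is now a theorem. The first term was established in \cite{Dy,LY}. For the second, the lower bound is due to \cite{FS1,FS2}, and the upper bound to \cite{YY,BCS} for integrable potentials and to \cite{BBCOS} for hard spheres.

Less is known when the particles interact in triples. Let $V\geq0$ be a bounded measurable function on $(\bR^3)^3$ which is not almost everywhere zero. We assume that $V$ is invariant under permutations and simultaneous translations of its three arguments, and that it vanishes when two of them are at distance at least $R_0$. On the torus $\Lambda$ of side $L$ we consider
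\[
H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j<k}V(x_i,x_j,x_k),
\]
acting on symmetric functions. Let $E_N$ be its ground state energy, and let $e(\rho)$ be the limit of $E_N/L^3$ as $L\to\infty$ with $N/L^3\to\rho$. The limit exists, is convex in $\rho$, and is the same for Dirichlet boundary conditions \cite{Ru}.

Nam, Ricaud and Triay proved in \cite{NRT2} that
\begin{equation}\label{eq:NRT}
e(\rho)=\tfrac16 b_3\rho^3\big(1+O(\rho^{c})\big)
\end{equation}
for some $c>0$, where $b_3$ is the three-body scattering energy; see \cite{NRT1} for trapped gases and \cite{JV} for hard cores. In \cite{NRT3} they conjectured that the first correction to \eqref{eq:NRT} is a multiple of $\rho^4$. Brooks \cite{Br} proved the counterpart of this conjecture in the Gross-Pitaevskii regime, where the box has the size of the healing length. To our knowledge, no correction to \eqref{eq:NRT} has been identified in the thermodynamic limit, and a Lee-Huang-Yang term has not been reached in either regime. Here we obtain both.

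To state the result we need few-body scattering solutions. For a translation invariant function $W$ of $n$ points, we write $\int W=\int W(0,x_2,\dots,x_n)\,dx_2\dots dx_n$. Let $h_n$ be the $n$-particle Hamiltonian on $\bR^{3n}$ and let $f_n=\lim_{t\to\infty}e^{-th_n}1$. Define symmetric functions $u_3,u_4,u_5$ recursively by
\[
\log f_n=\sum_{S\subset[n],\,|S|\geq3}u_S,\qquad u_S=u_{|S|}\big((x_i)_{i\in S}\big),\qquad[n]=\{1,\dots,n\}.
\]
We set $b_3=\int Vf_3>0$ and, for $n=4,5$,
\begin{equation}\label{eq:bn}
b_n=-\sum_{\substack{S,S'\subsetneq[n],\ |S|,|S'|\geq3\\ S\cup S'=[n]}}\int\nabla u_S\cdot\nabla u_{S'}\,\Big(f_n^2e^{-u_n}-\one_{|S\cap S'|=1}\,e^{2u_S+2u_{S'}}\Big),
\end{equation}
where the sum is over ordered pairs. We show in Appendix \ref{app} that these integrals converge absolutely.

\begin{theorem}\label{thm:main}
Let $V$ be as above. Then $e(\rho)=e_*(\rho)+o(\rho^5)$ as $\rho\to0$, where
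\begin{equation}\label{eq:main}
e_*(\rho)=\frac{b_3}{6}\rho^3+\frac{b_4}{24}\rho^4+\Big[\frac{b_5}{120}+\frac{2\sqrt2}{15\pi^2}\,b_3^{5/2}\Big]\rho^5 .
\end{equation}
\end{theorem}

{\it Remarks.}

\medskip
1) The last term in \eqref{eq:main} is the second term of \eqref{eq:LHY}, evaluated at the density dependent scattering length $\mathfrak a=b_3\rho/8\pi$. It depends on $V$ only through $b_3$. In contrast with \eqref{eq:LHY}, it is not the first correction: to see it, four- and five-body collisions must be resolved as well.

\medskip
2) The potential need not be small, smooth or rotation invariant. We do use its boundedness, so hard cores are not covered.

\bigskip
Our starting point is an idea of Basti, Cenatiempo, Olgiati, Pasqualetti and Schlein \cite{BCOPS}. To bound the energy of hard spheres in the Gross-Pitaevskii regime from above, they write the wave function as $F\Phi$, where the Jastrow factor $F$ is cut off at an intermediate length. The energy becomes the Dirichlet form of $\Phi$ with weight $F^2$ plus a soft potential, and $\Phi$ is chosen by Bogoliubov theory. A related reduction in two dimensions appears in \cite{FGJMO}, and the use of such a factorization for lower bounds goes back at least to \cite{LSY}.

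We include three-, four- and five-body correlations in $F$, and cut it off just below the healing length $\rho^{-1}$. In a large box $F^2$ cannot be expanded as in \cite{BCOPS}. We expand instead the factor by which $F$ changes when one particle is added. Together with the weighted Dirichlet form, this shows that the gas seen from a particle hardly changes when the particle is displaced. We can then average all residual potentials, in the spirit of the replacement lemmas of hydrodynamic limits \cite{GPV}. This works for the true ground state as well as for the trial state. What remains is a functional of the smoothed density, which we treat with the collective variables of Bogoliubov and Zubarev \cite{BZ}. Bose-Einstein condensation is not needed.

The plan is the following. Section \ref{sec:J} introduces the Jastrow factor. Section \ref{sec:fl} controls density fluctuations, and Section \ref{sec:red} derives the effective functional. We bound this functional from below in Section \ref{sec:low} and construct the trial state in Section \ref{sec:up}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. The few-body estimates are collected in Appendix \ref{app}.

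\section{The Jastrow factor and its energy}\label{sec:J}

Let $\gamma>0$ be a sufficiently small universal constant. Until Section \ref{sec:main} we assume $\rho^{-5}\leq L\leq\rho^{-7}$, with $\rho$ small. We set
\[
\eps=\rho^\gamma,\quad\ell^3=\frac1{\rho\sqrt\eps},\quad R=\frac\eps\rho,\quad R_*=\frac{\sqrt\eps}{\rho},\quad\tau=R^2,\quad\tau_*=R_*^2,\quad g=b_3\rho^2,
\]
and $q(k)=e^{-2\tau k^2}$. We write $a\lesssim a'$ if $a\leq Ca'$ with $C$ independent of $\rho$. We write $a\prec a'$, or $a=O_\prec(a')$, if $|a|\lesssim\rho^{-C'\gamma^2}a'$ with $C'$ universal. This notation absorbs logarithms, and the factor lost in it is at most $\eps^{-1/100}$.

Let $p_t$ be the kernel of $e^{t\Delta}$ on $\bR^3$, and let $P_t(x_1,x_2,x_3)=\int\prod_{i=1}^3p_t(x_i-y)\,dy$. Integrable kernels are periodized when used on $\Lambda$. For $n\geq3$ points we put
\[
r_S=\Big(1+\sum_{i<j\in S}|x_i-x_j|^2\Big)^{1/2},\qquad r=r_{[n]},\qquad d=\Big(\sum_{|T|=3}r_T^{-1}\Big)^{-1}.
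\]
Thus $r$ measures the size of the cluster, and $d\leq r$ the size of its smallest triple.

Given symmetric translation invariant functions $v_3,v_4,v_5$, we define the Jastrow factor $F=\exp\sum_Sv_S$. Then $H_NF=(\sum_SU_S)F$, where, with $v_n=0$ for $n\neq3,4,5$,
\begin{equation}\label{eq:Un}
U_n=V\one_{n=3}-\Delta v_n-\sum_{S\cup S'=[n]}\nabla v_S\cdot\nabla v_{S'},\qquad3\leq n\leq9 .
\end{equation}

\begin{lemma}\label{lm:scat}
There are $v_3,v_4,v_5\in C^1$, with bounded Laplacians and supported in $r\leq2R|\log\rho|^3$, with the following properties.

i) We have $|v_3|\lesssim r^{-4}$ and $|v_3+b_3\int_{\ell^2}^\tau P_t\,dt|\lesssim\min(r^{-4},\ell^2r^{-6})$. For $n=4,5$ we have $|v_n|\lesssim r^{-6}d^{-1}\one_{d\leq2\ell}$.

ii) We can write $U_n=b_3P_\tau\one_{n=3}+U_n'+U_n''$, where $\rho^n\int|U_n''|=o(\rho^5)$, $U_n'=0$ for $n\geq6$, and
\[
|U_3'|\lesssim(R+r)^{-8},\qquad|U_n'|\lesssim(\ell+r)^{-6}(\ell+d)^{1-n}\one_{r\leq2R|\log\rho|^3}\quad(n=4,5).
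\]

iii) We have $\int U_3'=0$, $\int U_5'=b_5+o(1)$ and
\[
\frac{\rho^4}{24}\int U_4'=\frac{b_4\rho^4}{24}+\cC+o(\rho^5),\qquad\cC=g^2\int\frac{2q-q^2}{4k^2}\dk .
\]
\end{lemma}

The proof is given in Appendix \ref{app}.

We regard wave functions in Fock space as functions of finite configurations $X\subset\Lambda$, with the measure $dX=\sum_N(N!)^{-1}dx_1\dots dx_N$. We use throughout that
\[
\int\sum_{x\in X}\Theta(x,X\setminus x)\,dX=\iint\Theta(x,Y)\,dx\,dY
\]
for any integrable $\Theta$. A normalized, translation invariant $\Psi\geq0$ defines the probability measure $\nu=\Psi^2dX$, with correlation functions $\rho^{(n)}(S)=\int\Psi(S\cup Y)^2dY$, $|S|=n$. If $\rho^{(1)}=\rho$, then $\nu^x=\rho^{-1}\Psi(x\cup Y)^2dY$ is the law of the other particles, given one at $x$. We write $\nu(\cdot)$ for expectations and $\|\cdot\|_p$ for the norm of $L^p(\nu)$. For a translation invariant $W$ we set
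\[
\langle W\rangle=\int W\rho^{(n)}=L^{-3}\,\nu\Big(\sum\nolimits^{\neq}W\Big),
\]
where $\sum^{\neq}$ runs over ordered tuples of distinct particles. The relative density fluctuation at scale $\sqrt t$ is
\[
\eta_t(x)=\rho^{-1}\sum_{y\in X}p_t(x-y)-1,\qquad\eta=\eta_\tau .
\]
We omit the argument of such stationary fields inside expectations.

To exclude crowded configurations, let $n_s=1+\rho^{1-\gamma^2}s^3$ and
\[
m(X)=\sup_{y\in\Lambda,\ 1\leq s\leq L}n_s^{-1}\sum_{x\in X}\big(2-|x-y|/s\big)_+,\qquad\Theta_M=\min\{1,(M-m)_+\}.
\]
A ball of radius $s\geq1$ contains at most $m\,n_s$ particles. The cutoff $\Theta_M$ does not increase when a particle is added, and $|\nabla\Theta_M|^2\lesssim L^3\one_{M-1\leq m\leq M}$.

\begin{lemma}\label{lm:good}
There are $M$ and $k_0\geq9$, depending only on $\gamma$, such that $\rho^{(k_0)}\lesssim\rho^{k_0}$ implies $\nu(m>M-3)\leq\rho^{100}$ for small $\rho$.
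\end{lemma}

\begin{proof}
There is a family of at most $\rho^{-22}$ balls such that, if $m>M-3$, one of them, say of radius $s$, contains at least $cMn_s$ particles; here $c$ is universal. If $cM\geq2k_0$, Markov's inequality for the factorial moment bounds the probability of this event by $C(\rho s^3/n_s)^{k_0}\leq C\rho^{\gamma^2k_0}$ for each ball. Take $k_0\geq123/\gamma^2$.
\end{proof}

We fix this $M$. We call $\Psi\geq0$ \emph{admissible} if it is normalized, translation invariant, Lipschitz, supported in $\{m\leq M\}$, and satisfies $\rho^{(1)}=\rho$ and $\rho^{(n)}\leq C_*\rho^n$ for $n\leq9$. All estimates are uniform over admissible states with a given $C_*$. On the support of such a state, $|\eta_t|\prec1$ for $t\geq\ell^2$. Integrating by parts, its energy per unit volume is
\begin{equation}\label{eq:gsr}
\cE(\Psi)=D+\sum_{n=3}^9\frac{\langle U_n\rangle}{n!},\qquad D=L^{-3}\int F^2\,|\nabla(\Psi/F)|^2\,dX .
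\end{equation}

\section{Estimating density fluctuations}\label{sec:fl}

We describe the insertion of a particle by the function $\psi$ defined through
\[
F(x\cup Y)^2/F(Y)^2=\exp\big(-g(\tau-\ell^2)-\psi(x;Y)\big).
\]
By translation invariance,
\begin{equation}\label{eq:J}
D=\int|J(x,Y)|^2dY,\qquad J(x,Y)=\big(\nabla_x+\tfrac12\nabla_x\psi(x;Y)\big)\Psi(x\cup Y).
\end{equation}
Let $d_2(x)$ be one plus the distance from $x$ to the second nearest point of $Y$.

\begin{lemma}\label{lm:ins}
Suppose $m(Y)\leq M+2$. Then $|\psi|\lesssim1$ and, for every $x$,
\begin{equation}\label{eq:incr}
\rho\int|\psi(y;x\cup Y)-\psi(y;Y)|\,dy\lesssim1 .
\end{equation}
Moreover, with $\eta_t$ computed from $Y$,
\begin{equation}\label{eq:psi}
\psi=g\int_{\ell^2}^\tau\big(2\eta_{2t}+p_t*\eta_t^2\big)dt+\psi_0,\qquad|\psi_0|\prec d_2^{-4}+\rho^2\ell^2 .
\end{equation}
\end{lemma}

\begin{proof}
Sums over $s,s'$ are dyadic. The number of $n$-point sets containing $x$ with $r\leq s$ and $d\leq s'$ is $\lesssim n_s^{n-3}n_{s'}^2$. Also $\sum_{s'\leq2\ell}n_{s'}^2/s'\lesssim1$. By Lemma \ref{lm:scat} i), sets with $r\sim s$ therefore contribute $O(s^{-4}n_s^2)$ to $\sum_{S\ni x}|v_S|$ if $n=3$, and $O(s^{-6}n_s^2)$ if $n=4,5$. The sum over $s\prec R$ is bounded, because $\rho R=\eps$. The same count, with $\rho\,dy$ added to the counting measure of $Y$, gives \eqref{eq:incr}.

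Next, split $-b_3\int_{\ell^2}^\tau P_t\,dt$ off from $v_3$. Summed over pairs in $Y$, it gives the constant $g(\tau-\ell^2)$ and the integral in \eqref{eq:psi}, up to diagonal terms $\prec\rho/\ell\leq\rho^2\ell^2$. The rest of $v_3$, together with $v_4$ and $v_5$, contributes at most $C\sum_{s\gtrsim d_2}\min(s^{-4},\ell^2s^{-6})n_s^2$. Here scales $s>R_*$ carry only a negligible Gaussian tail. This gives the bound on $\psi_0$.
\end{proof}

Let $\Psi$ be admissible. Under $\nu$ and under every $\nu^x$, the probability that $d_2\leq s$ is $\lesssim\rho^2s^6$. Hence, for each of these measures,
\begin{equation}\label{eq:psi0}
\|\psi_0\|_{L^1}\prec\rho^2\ell^2=\rho^{4/3}\eps^{-1/3},\qquad\|\psi_0\|_{L^2}\prec\rho .
\end{equation}
We introduce
\[
\fh^2=\sup_{|a|\leq R_*}\frac1\rho\int|\Psi(a\cup Y)-\Psi(0\cup Y)|^2dY,\qquad\fv=\|\eta_{\tau_*}\|_2^2,\qquad\Xi=1+\frac{\eps D}{\rho^5}+\frac{\eps^{3/2}\fv}{\rho^2},
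\]
and $\ff(s)=(\rho s^3)^{-1/2}+\fh+\sqrt\fv$. For arbitrary $a$, the triangle inequality bounds the distance in the definition of $\fh$ by $(1+|a|/R_*)\fh$. We will see that $\Xi\prec1$ at low energy. For a kernel $W$, let $[W]_s$ be the integral of the function obtained by maximizing $|W|$ over displacements of each variable by at most $s$.

\begin{lemma}\label{lm:fl}
Let $\ell\leq s\leq R_*$, let $\ph$ be a function on $\Lambda^j$ with $j\leq4$, and let $Z=\sum^{\neq}\ph-\rho^j\int_{\Lambda^j}\ph$. Then the norm of $Z$ in $L^2(\nu)$, and in every $L^2(\nu^x)$, is $\prec\rho^j[\ph]_s\ff(s)$.
\end{lemma}

\begin{proof}
We may assume that $|\ph|\leq1$ and that $\ph$ is supported in a product of cubes $Q_i$ of side $\sim s$, with centers $c_i$. With $\bar n=\rho s^3\geq1$, we have to prove the bound $\bar n^j\ff(s)$. Let $\pi_i=p_{\tau_*}(\cdot-c_i)$. For $i=1,\dots,j$ in turn, we integrate the kernel over its $i$-th variable and multiply it by $\pi_i$ in this variable. The $i$-th step changes $\sum^{\neq}\ph$ by
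\[
I(X)=\sum_{y\in X}\Big[\phi(y;X\setminus y)-\pi_i(y)\int\phi(y';X\setminus y)\,dy'\Big],
\]
where $\phi$ denotes the sum over the other variables. Every kernel that occurs is bounded by $C\prod_l(\one_{Q_l}+s^3\pi_l)(y_l)$. Each of these factors is bounded, and its sum over the particles is $\prec\bar n$. Thus $|\phi(y;Y)|\prec\bar n^{j-1}\one_{Q_i}(y)$, and adding a particle changes $I$ by $O_\prec(\bar n^{j-1})$.

Write $\Psi_y=\Psi(y\cup Y)$ and $I_y=I(y\cup Y)$. Then
\[
\nu(I^2)=\iiint\pi_i(y')\,\phi(y;Y)\big[\Psi_y^2I_y-\Psi_{y'}^2I_{y'}\big]\,dy\,dy'dY,
\]
and the bracket equals $(\Psi_y-\Psi_{y'})(\Psi_yI_y+\Psi_{y'}I_{y'})+\Psi_y\Psi_{y'}(I_y-I_{y'})$. We have
\[
\iint(\one_{Q_i}+s^3\pi_i)(y)\,\Psi_y^2I_y^2\,dy\,dY\prec\bar n\,\nu(I^2).
\]
Cauchy-Schwarz now gives $\|I\|_2^2\prec\bar n^j\fh\|I\|_2+\bar n^{2j-1}$, so that $\|I\|_2\prec\bar n^j(\fh+\bar n^{-1/2})$. After the last step we are left with
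\[
\rho^j\Big(\int\ph\Big)\Big[\prod_i\big(1+\eta_{\tau_*}(c_i)\big)+O_\prec\big((\rho R_*^3)^{-1}\big)\Big].
\]
This proves the claim for $\nu$. For $\nu^x$, we average the inequality $\Psi_x^2\leq2\Psi_y^2+2(\Psi_x-\Psi_y)^2$ against $p_{\tau_*}(x-y)dy$. Since $|Z|\prec\bar n^j$ and its increments are $\prec\bar n^{j-1}$, we get $\nu^x(Z^2)\prec\nu(Z^2)+\bar n^{2j-2}+\fh^2\bar n^{2j}$.
\end{proof}

\begin{prop}\label{prop:av}
We have $\fh\prec\rho\sqrt\Xi$. Consequently, for $\ell\leq s\leq R_*$,
\begin{equation}\label{eq:f}
\|\eta_{s^2}\|_2+\|\eta_{s^2}(y)\|_{L^2(\nu^x)}\prec\ff(s)\prec(\rho s^3)^{-1/2}+\rho\eps^{-3/4}\sqrt\Xi\lesssim(\rho s^3)^{-1/2}\sqrt\Xi .
\end{equation}
Let $W$ be a translation invariant function of $2\leq n\leq5$ points. Then, for the same $s$ and for $t\leq\tau_*$,
\begin{align}
|\langle W\rangle-\langle e^{t\Delta}W\rangle|&\prec\rho^n[W]_s\,\fh\,\ff(s),\label{eq:av1}\\
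\Big|\langle W\rangle-\rho^n\int W\Big|&\prec\rho^n[W]_s\big(\rho^{1/2}s^{-3/2}+\rho^2\eps^{-3/2}\big)\,\Xi .\label{eq:av2}
\end{align}
\end{prop}

\begin{proof}
We integrate $\nabla_x(e^{\psi/2}\Psi)=e^{\psi/2}J$ along the segment from $0$ to $a$. Only configurations with $m(Y)\leq M$ matter, and for these $\psi$ is bounded. Hence
\[
|\Psi_a-\Psi_0|\lesssim|a|\int_0^1|J(\theta a,Y)|\,d\theta+\big(|\psi(0;Y)|+|\psi(a;Y)|\big)\Psi_0 .
\]
By \eqref{eq:J}, \eqref{eq:psi}, \eqref{eq:psi0} and Lemma \ref{lm:fl},
\[
\fh\prec R_*\sqrt{D/\rho}+\rho+\rho^2\int_{\ell^2}^\tau\ff(\sqrt t)\,dt\lesssim\rho\sqrt\Xi+\eps^2\fh .
\]
Absorbing the last term gives the bound on $\fh$, and \eqref{eq:f} follows.

Shifting one variable of $W$ by $a$ changes $\langle W\rangle$ by $\int(\Psi_a^2-\Psi_0^2)Z\,dY$. Here $Z$ is the sum of $W$ over the other variables, with the chosen one placed at $0$. Since $\int\Psi_a^2\,dY=\int\Psi_0^2\,dY$, we may subtract $\rho^{n-1}\int W$ from $Z$. By Cauchy-Schwarz and Lemma \ref{lm:fl}, the change is $\prec(1+|a|/R_*)\rho^n[W]_s\fh\ff(s)$. Shifts preserve $[W]_s$, so averaging over Gaussian shifts of all variables proves \eqref{eq:av1}. Finally, since $\nu(\eta_{\tau_*})=0$,
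\[
\begin{split}
\langle e^{\tau_*\Delta}W\rangle&=\rho^n\int W\,\Big[\nu\Big(\prod_i\big(1+\eta_{\tau_*}(x_i)\big)\Big)+O_\prec\big((\rho R_*^3)^{-1}\big)\Big]\\
&=\rho^n\int W\,\big[1+O_\prec(\fv+\rho^2\eps^{-3/2})\big].
\end{split}
\]
Together with \eqref{eq:av1}, this gives \eqref{eq:av2}.
\end{proof}

\section{Reduction to an effective functional}\label{sec:red}

The effective potential energy is
\[
Q=g\rho\,\nu\Big(\frac{\eta^2}2+\frac{\eta^3}6\Big)-\frac g2\int q\,\dk .
\]
Here and below we replace sums $L^{-3}\sum_k$ over the dual lattice by integrals. All summands in the energy are Lipschitz with gradient $\lesssim e^{-\tau k^2}$, so the error is $O(R^{-3}L^{-1})=O(\rho^7)$.

\begin{prop}\label{prop:red}
For every admissible $\Psi$,
\[
\cE(\Psi)=\sum_{n=3}^5\frac{b_n\rho^n}{n!}+\cC+D+Q+o(\rho^5)+O(\eps^{1/5}\rho^5\Xi).
\]
\end{prop}

\begin{proof}
We insert Lemma \ref{lm:scat} into \eqref{eq:gsr}. The terms $\langle U_n''\rangle$ are $o(\rho^5)$, because $\rho^{(n)}\lesssim\rho^n$. To the terms $U_n'$ we apply \eqref{eq:av2}. Since $[U_3']_R\lesssim R^{-2}$, we have $\langle U_3'\rangle=O(\rho^6\Xi)$. For $n=4,5$ we split $U_n'$ into dyadic pieces on which $\ell+d\sim s$, with $\ell\leq s\prec R$. Each piece has $[\,\cdot\,]_s\prec s^{2(n-4)}$. The errors in \eqref{eq:av2} are therefore
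\[
\begin{split}
&\prec\rho^4\big(\rho^{1/2}\ell^{-3/2}+\rho^2\eps^{-3/2}\big)\Xi\lesssim\eps^{1/4}\rho^5\Xi\qquad\text{for }n=4,\\
&\prec\rho^5\big(\rho^{1/2}R^{1/2}+R^2\rho^2\eps^{-3/2}\big)\Xi\lesssim\eps^{1/2}\rho^5\Xi\qquad\text{for }n=5.
\end{split}
\]
It remains to compute $\langle P_\tau\rangle$. With $S_j=\sum_{x\in X}p_\tau(x)^j\prec\rho R^{3-3j}$ and $S_1=\rho(1+\eta)$,
\[
\langle P_\tau\rangle=\nu(S_1^3-3S_1S_2+2S_3)=\rho^3\nu\big((1+\eta)^3\big)-3\rho^2p_{2\tau}(0)+O_\prec\big(\rho^2R^{-3}\|\eta\|_2+\rho R^{-6}\big).
\]
By \eqref{eq:f}, $b_3\langle P_\tau\rangle/6=b_3\rho^3/6+Q+O(\eps\rho^5\Xi)$.
\end{proof}

We record two facts for the next sections. First, let $\tau_1=\rho^{-4/3}$ and $q_1=e^{-2\tau_1k^2}$, and decompose
\begin{equation}\label{eq:split}
\psi=\psi_1+\psi_2,\qquad\psi_1=2g\int_{\tau_1}^\tau\eta_{2t}\,dt,\qquad\psi_2=\psi_0+2g\int_{\ell^2}^{\tau_1}\eta_{2t}\,dt+g\int_{\ell^2}^\tau p_t*\eta_t^2\,dt .
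\end{equation}
Both parts are bounded. We have $p_\tau*\psi_1=g(q_1-q)k^{-2}\eta$, where functions of $k$ act as Fourier multipliers. Moreover,
\begin{equation}\label{eq:A}
1+g\frac{q_1-q}{k^2}=A(k)+O(\rho^{2/3}),\qquad A(k)=1+g\frac{1-q}{k^2}.
\end{equation}
Second, let $f,f'$ be stationary fields and let $h=(p_t*f)(p_t*f')$. The identity $p_t(x-y)p_t(x-y')=p_{2t}(y-y')\,p_{t/2}(x-\frac{y+y'}2)$ and H\"older's inequality give
\begin{equation}\label{eq:prod}
\Big|L^{-3}\nu\Big(\sum_{x\in X}h(x)\Big)-\rho\,\nu(h)\Big|\leq\rho\|\eta_{t/2}\|_2\min\big\{\|f\|_\infty\|f'\|_2,\ \|f\|_4\|f'\|_4\big\}.
\end{equation}

\section{Lower bound for the effective functional}\label{sec:low}

For $\theta\in\{1,2\}$, let $\kappa_\theta$ be the positive solution of $k^2\kappa A+k^2\kappa^2q/2=\theta g$, that is,
\[
\kappa_\theta=\frac{2\theta g}{k^2\big(A+\sqrt{A^2+2\theta gq/k^2}\big)},\qquad\text{and set}\qquad\cB_\theta=\frac12\int q\,(k^2\kappa_\theta-\theta g)\dk .
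\]
On the torus we put $\kappa_\theta(0)=0$. Since $|k^2\kappa_\theta-\theta g|\lesssim g^2/k^2$, we have $|\cB_\theta|\lesssim\rho^5/\eps$. The case $\theta=2$ will only serve to bound $D$.

\begin{prop}\label{prop:bog}
For every admissible $\Psi$ and $\theta\in\{1,2\}$,
\[
D+\theta Q\geq\cB_\theta+\tfrac1{12}\,g\rho\,\nu(|\eta|^3)-C\eps\rho^5\Xi .
\]
\end{prop}

\begin{proof}
Write $\kappa=\kappa_\theta$. Measure $k$ in units of $\sqrt g$. The function $k^2\kappa A/(\theta g)$ is $O(|k|)$ for $|k|\leq1$ and $1+O(|k|^{-2})$ for $|k|\geq1$. Its derivatives of order $j\geq1$ are $O(|k|^{-j}\min(|k|,|k|^{-2}))$. The constants are universal as long as $g\tau\leq1$. By a dyadic decomposition, $k^2\kappa A$ is therefore convolution with a measure of total variation at most $C_0\theta g$, with $C_0$ universal. In the same way, the kernel of $\nabla\kappa$ has norm $\lesssim\rho\log L$ in $L^1(\Lambda)$.

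Let $\rho^{19/20}\leq\delta\leq\rho^{9/10}$. We truncate the density fluctuation and define a vector field by
\[
\zeta=\max\{-\delta,\min\{\eta,\delta\}\},\qquad B_0=\tfrac12\nabla\kappa\zeta,\qquad B=p_\tau*B_0 .
\]
We evaluate $B$ at $x$ in the configuration $X=x\cup Y$, and $\dv B$ is the full divergence in $x$ at fixed $Y$. Thus
\begin{equation}\label{eq:div}
\dv B=\frac12(\Delta\kappa\,p_\tau*\zeta)(x)+\frac1{2\rho}\int(\nabla\kappa p_\tau)(x-y)\cdot\nabla p_\tau(x-y)\,\one_{|\eta(y)|\leq\delta}\,dy .
\end{equation}
We have $|B_0|,|B|\prec\rho\delta$, $|\dv B|\prec\rho^2\delta/\eps$ and $|\nabla\psi_1|\prec\rho$. We expand $\iint|J+e^{\psi_2}B\Psi|^2\,dx\,dY\geq0$ and integrate by parts in $x$. This gives
\[
D\geq\rho\,\nu^0\Big(e^{\psi_2}\big(\dv B-B\cdot\nabla\psi_1\big)-e^{2\psi_2}|B|^2\Big).
\]
By \eqref{eq:split}, \eqref{eq:psi0} and \eqref{eq:f},
\[
\nu^0(|\psi_2|)\prec\rho^2\ell^2+\rho^{3/2}\tau_1^{1/4}\sqrt\Xi+\rho\,\Xi/\ell\lesssim\rho^{7/6}\Xi .
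\]
Dropping the exponentials thus costs $O_\prec(\rho^{25/6}\delta\,\Xi/\eps)$. We call an error \emph{small} if it is $O(\rho^{5+1/20}\Xi)$; this one is small.

Next we evaluate the three terms. In \eqref{eq:div}, removing the characteristic function costs $\prec\rho R^{-4}\nu(|\eta|>\delta)$, which is small by Chebyshev's inequality and \eqref{eq:f}. Since $\nabla p_t(0)=0$, we may compute $\nabla\psi_1(x)$ from $X$ instead of $Y$. We then apply \eqref{eq:prod} to $|B|^2$ and to $B\cdot\nabla\eta_{2t}$, using $\|\nabla\eta_t\|_2\lesssim t^{-1/2}\|\eta_{t/2}\|_2$. The errors are $\prec\rho^3\delta^2\|\eta_{\tau/2}\|_2$ and
\[
\prec\rho^4\delta\int_{\tau_1}^\tau t^{-1/2}\|\eta_{t/2}\|_2^2\,dt\prec\rho^{13/3}\delta\,\Xi ,
\]
and both are small. Finally, $|\kappa g(1-q_1)|\lesssim g^2\tau_1=\rho^{8/3}$, so replacing $q_1$ by $1$ also gives a small error. Up to small errors, we have shown that
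\[
D\geq\frac12\int k^2\kappa q\,\dk-\frac\rho2\,\nu(\eta\,k^2\kappa A\zeta)-\frac\rho4\,\nu(\zeta\,k^2\kappa^2q\,\zeta).
\]
We write $\eta=\zeta+(\eta-\zeta)$ and use the equation for $\kappa$ and the bound $|k^2\kappa A\zeta|\leq C_0\theta g\delta$. Again up to small errors,
\begin{equation}\label{eq:G}
D+\theta Q\geq\cB_\theta+\theta g\rho\Big[\frac{\nu(|\eta|^3)}{12}+G(\delta)\Big],\qquad G(\delta)=\nu\Big(w(\eta)-\frac{\zeta^2}2-\frac{C_0}2\,\delta|\eta-\zeta|\Big),
\end{equation}
where $w(\eta)=\eta^2/2+\eta^3/6-|\eta|^3/12$.

It remains to choose $\delta$. Since $\eta\geq-1$, we have $w\geq\eta^2/4$. Let $C_1=4(1+C_0)$. The integrand of $G$ is at least $-\delta\eta^2$ if $|\eta|\leq\delta$, at least $-C_1\eta^2$ if $\delta<|\eta|\leq C_1\delta$, and at least $\eta^2/8$ otherwise. With $T(\delta)=\nu(\eta^2\one_{|\eta|>\delta})$, this means
\[
G(\delta)\geq-\delta\|\eta\|_2^2+\big[(C_1+\tfrac18)\,T(C_1\delta)-C_1T(\delta)\big].
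\]
Consider the values $\delta_j=C_1^j\rho^{19/20}\leq\rho^{9/10}$, $j\geq0$. If the bracket is non-negative for one of them, we choose it. Otherwise $T(\delta_{j+1})\leq\frac{8C_1}{8C_1+1}T(\delta_j)$ for all these $j$, and we choose the last one. In both cases $G(\delta)\geq-C\rho^{c}\|\eta\|_2^2$ with a universal $c>0$. Since $\|\eta\|_2^2\prec\rho^2\eps^{-3}\Xi$, the claim follows from \eqref{eq:G} if $\gamma$ is small enough.
\end{proof}

\begin{prop}\label{prop:low}
Every admissible $\Psi$ satisfies $\cE(\Psi)\geq e_*(\rho)-o(\rho^5)$.
\end{prop}

\begin{proof}
We may assume $\cE(\Psi)\leq e_*(\rho)$. We first show that $\Xi\prec1$. Put $\beta=\eps^{-1}+\eps^{1/5}\Xi$. Since $\cC\geq0$, Proposition \ref{prop:red} gives $Q\leq D+Q\lesssim\beta\rho^5$. Proposition \ref{prop:bog} then yields
\[
D=2(D+Q)-(D+2Q)\lesssim\beta\rho^5,\qquad\nu(|\eta|^3)\lesssim\beta\rho^2 .
\]
By the definition of $Q$, it follows that $\|\eta\|_2^2-p_{2\tau}(0)/\rho\lesssim\beta\rho^2$. Now
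\[
\rho^{-2}\langle p_{2t}(x_1-x_2)\rangle=1+\|\eta_t\|_2^2-p_{2t}(0)/\rho .
\]
We compare $t=\tau$ with $t=\tau_*$ by means of \eqref{eq:av1}, and obtain $\fv\prec(\rho R_*^3)^{-1}+\beta\rho^2+\fh\ff(R)$. Using the middle bound in \eqref{eq:f}, we arrive at $\Xi\prec1+\sqrt\Xi+\eps^{3/4}\Xi$. Hence $\Xi\prec1$.

Propositions \ref{prop:red} and \ref{prop:bog} now give $\cE(\Psi)\geq\sum_nb_n\rho^n/n!+\cC+\cB_1-o(\rho^5)$. With $\vartheta=2q-q^2\in[0,1]$,
\[
\cC+\cB_1=\frac12\int\Big[\sqrt{(k^2+g)^2-g^2\vartheta}-k^2-g+\frac{g^2\vartheta}{2k^2}\Big]\dk .
\]
After rescaling $k$ by $\sqrt g$, the integrand is $O(\min(|k|^{-2},|k|^{-4}))$, and $\vartheta\to1$ because $g\tau\to0$. Therefore $g^{-5/2}(\cC+\cB_1)$ converges to
\begin{equation}\label{eq:int}
\frac12\int\Big[\sqrt{k^4+2k^2}-k^2-1+\frac1{2k^2}\Big]\dk=\frac{2\sqrt2}{15\pi^2},
\end{equation}
which completes the proof.
\end{proof}

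\section{Bounds on the trial state}\label{sec:up}

Fix $K\geq1$. Constants in this section may depend on $K$. We define a multiplier $\kappa$ by
\[
\frac1\kappa=\frac1K+\mathcal L,\qquad\mathcal L=\frac1{\sqrt{1+2g/k^2}-1}=\frac{k^2+\sqrt{k^2(k^2+2g)}}{2g}.
\]
The function $x\mapsto x+\sqrt{x(x+2g)}$ vanishes at zero, is positive for $x>0$, and extends to a holomorphic self-map of the upper half-plane. It is thus a Bernstein function, so that $e^{-t\mathcal L}$ is convolution with a symmetric probability measure \cite[Chapters 5, 6]{SSV}. This has two consequences. First, $\kappa$ is convolution with a positive measure of mass $K$. Second, $\nu(f^3\mathcal Lf)\geq0$ for smooth stationary fields $f$, since $e^{-t\mathcal L}$ contracts the $L^4$ norm. We also note that $\kappa\leq g/k^2$, and that the kernel of $\nabla\kappa$ has $L^1$ norm $\lesssim\rho$, by a dyadic decomposition.

Our trial state is
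\begin{equation}\label{eq:trial}
\Psi(X)=\text{const}\cdot z^{|X|/2}\,\Theta_M(X)\,F(X)\,\exp\Big(-\frac1{2\rho}\sum_{\{x,y\}\subset X}(\kappa p_{2\tau})(x-y)\Big).
\end{equation}
The last factor is a regularized form of the phonon ground state of \cite{BZ,RC}. Let $\lambda(x)=\Psi(x\cup X)^2/\Psi(X)^2$. By definition, $\lambda$ satisfies the Georgii-Nguyen-Zessin identity \cite{NZ}
\begin{equation}\label{eq:GNZ}
\nu\Big(\sum_{x\in X}f(x)H(X)\Big)=\int f(x)\,\nu\big(\lambda(x)H(x\cup X)\big)\,dx .
\end{equation}
With $\ph=\kappa\eta_{2\tau}\geq-K$ and a constant $\alpha$ proportional to $z$, we have
\[
\lambda\leq\lambda_0:=\rho\,\alpha\,e^{-\ph-\psi}\lesssim\alpha\rho ,
\]
and $\lambda=\lambda_0$ if $m(X)\leq M-3$. Hence $\rho^{(n)}\leq(C\alpha\rho)^n$ for all $n$. For bounded $\alpha$, Lemma \ref{lm:good} shows that $\lambda=\lambda_0$ outside an event of probability $\rho^{100}$.

The density $\rho^{(1)}=\nu(\lambda)$ is continuous in $\alpha$ and vanishes at $\alpha=0$. If $\rho^{(1)}\leq\rho$, then $\nu(\ph)\leq0$, and Jensen's inequality gives $\nu(\lambda_0)\gtrsim\alpha\rho$. This is impossible if $\alpha$ is a sufficiently large constant. We can therefore choose $\alpha\sim1$ with $\rho^{(1)}=\rho$. Then $\Psi$ is admissible.

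\begin{lemma}\label{lm:L4}
We have $|\alpha-1|+\|\ph\|_4\lesssim\rho\eps^{-3/2}$, and $\|\eta_t\|_4\lesssim(\rho t^{3/2})^{-1/2}$ for $\ell^2\leq t\leq2\tau$.
\end{lemma}

\begin{proof}
Define $I_t$ by
\begin{equation}\label{eq:I}
\eta_t=\alpha\,p_t*e^{-\ph-\psi}-1+I_t .
\end{equation}
By \eqref{eq:incr} and the finite mass of $\kappa$, adding a particle changes $I_t$ by at most $\omega=C/(\rho t^{3/2})\lesssim1$. We argue as in Stein's method for concentration \cite{Ch}. By \eqref{eq:GNZ},
\[
\nu(I_t^4)=\frac1\rho\int p_t(x)\,\nu\Big(\lambda_0(x)\big[I_t(x\cup X)^3-I_t(X)^3\big]\Big)dx+O(\rho^{50})\lesssim\omega\,\nu(I_t^2)+\omega^3 .
\]
Thus $\|I_t\|_4\lesssim(\rho t^{3/2})^{-1/2}$.

For $t=2\tau$, equation \eqref{eq:I} reads
\[
\ph/K+\mathcal L\ph=\alpha e^{-\ph}-1+f,\qquad f=I_{2\tau}+\alpha\big(p_{2\tau}*e^{-\ph-\psi}-e^{-\ph}\big).
\]
Let $\ph_*$ be the constant solving $\ph_*/K=\alpha e^{-\ph_*}-1$. We subtract the two equations, multiply by $(\ph-\ph_*)^3$ and take expectations. The term with $\mathcal L$ and the exponential term have favourable signs, so $\|\ph-\ph_*\|_4\leq K\|f\|_4$. Since $\nu(\ph)=0$, it follows that $|\alpha-1|+\|\ph\|_4\lesssim\|f\|_4$.

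Let $y_0=\sup_{\ell^2\leq t\leq2\tau}\|p_t*|\psi|\|_4$ and $y=y_0+|\alpha-1|+\|\ph\|_4$. By \eqref{eq:I}, we have $\|\eta_t\|_4\lesssim(\rho t^{3/2})^{-1/2}+y$. Since $\|\nabla\ph\|_4\lesssim\rho\|\eta_{2\tau}\|_4$,
\[
\|f\|_4\lesssim\|I_{2\tau}\|_4+y_0+R\|\nabla\ph\|_4\lesssim\rho\eps^{-3/2}+y_0+\eps y .
\]
Next, $d_2(x)^{-4}\leq\sum_{x'\in X}(1+|x-x'|)^{-4}$ implies the pointwise bound
\begin{equation}\label{eq:sup}
p_t*|\psi_0|\prec\rho\qquad(t\geq\ell^2).
\end{equation}
Hence \eqref{eq:psi} gives $y_0\prec\rho+\rho^2\int_{\ell^2}^\tau\|\eta_t\|_4\,dt\lesssim\rho+\eps^2y$. Together, these inequalities give $y\lesssim\rho\eps^{-3/2}=(\rho R^3)^{-1/2}$.
\end{proof}

\begin{prop}\label{prop:up}
The state \eqref{eq:trial} satisfies $\cE(\Psi)\leq e_*(\rho)+c_K\rho^5+o(\rho^5)$, where $c_K\to0$ as $K\to\infty$.
\end{prop}

\begin{proof}
We linearize $\lambda_0$. Since $\ph$ is bounded below and $\psi_1,\psi_2$ are bounded,
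\[
\lambda_0/\rho=\alpha-\ph-\psi_1+\mathcal R,\qquad|\mathcal R|\lesssim|\psi_2|+\ph^2+\psi_1^2+(\alpha-1)^2 .
\]
By \eqref{eq:psi0} and \eqref{eq:sup}, $\|p_\tau*|\psi_0|\|_2\prec\rho^{7/6}\eps^{-1/6}$. Lemma \ref{lm:L4} bounds the other terms in \eqref{eq:split} and in $\mathcal R$ by $O(\rho^{7/6})$ in $L^2(\nu)$. So $\|p_\tau*\mathcal R\|_2\lesssim\rho^{7/6}/\eps$.

Let $a$ be a bounded, real, even multiplier. We use \eqref{eq:GNZ} with $f=p_\tau$ and $H=(a\eta)(0)$. Here $\nu(H)=0$ and $H(x\cup X)=H(X)+\rho^{-1}(ap_\tau)(x)$. With $p_\tau*\ph=\kappa q\eta$ and \eqref{eq:A}, we get
\[
\rho\,\nu\big(\eta\,a(A+\kappa q)\eta\big)=L^{-3}\sum_kaq+O(\rho^{3+1/10}\sup|a|).
\]
Since $A+\kappa q\geq1$, we may divide $a$ by it. This determines the structure factor:
\begin{equation}\label{eq:S}
\rho\,\nu(\eta\,a\eta)=L^{-3}\sum_k\frac{aq}{A+\kappa q}+O(\rho^{3+1/10}\sup|a|).
\end{equation}

We now compute $D$. The gradient of $\Theta_M$ contributes $O(\rho^{10})$. Indeed, the state with $\Theta_M$ replaced by $\one_{m\leq M}$ obeys the same bounds on $\rho^{(n)}$, so Lemma \ref{lm:good} applies to it as well. The logarithmic gradient of the last factor in \eqref{eq:trial} with respect to $x\in X$ is $-\frac12\nabla\ph(x)$, and $\nabla\ph=p_\tau*\nabla\kappa\eta$. By \eqref{eq:prod} and Lemma \ref{lm:L4},
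\[
D=\frac\rho4\,\nu(\eta\,k^2\kappa^2q\,\eta)+O(\rho^6\eps^{-9/2}).
\]
Also $\nu(|\eta|^3)\lesssim\rho^3\eps^{-9/2}$. From \eqref{eq:S} we obtain $D\lesssim\rho^5/\eps$ and, with $a=e^{-2(\tau_*-\tau)k^2}$, also $\fv\lesssim\rho^2\eps^{-3/2}$. Thus $\Xi\lesssim1$. Moreover,
\[
\cC+D+Q=\int\Big[\frac{k^2\kappa^2q^2/4+gq/2}{A+\kappa q}-\frac{gq}2+g^2\,\frac{2q-q^2}{4k^2}\Big]\dk+o(\rho^5).
\]
Rescale $k$ by $\sqrt g$. For large $k$, both $\kappa$ and $A+\kappa q-1$ equal $k^{-2}+O(k^{-4})$, so the terms of order $k^{-2}$ cancel. The integrand is therefore $O(\min(|k|^{-2},|k|^{-4}))$, uniformly in $\rho$ and $K$. As $\rho\to0$, we have $q,A\to1$. Letting then $K\to\infty$, the integrand converges to that of \eqref{eq:int}. The claim follows from dominated convergence and Proposition \ref{prop:red}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

To apply Proposition \ref{prop:low}, we need bounds on the correlation functions of the ground state.

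\begin{lemma}\label{lm:corr}
Let $L\geq10\mu^{-1/2}$, let $N$ minimize $E_N-\mu N$, and let $\Psi_N>0$ be the ground state of $H_N$. For every $n$ there is $C_n$ such that $\rho^{(n)}\leq C_n\mu^{n/2}$ for all sufficiently small $\mu>0$.
\end{lemma}

\begin{proof}
We start with a rough bound on the energy with Neumann conditions. Let $\phi$ be a function of three particles in a cube of side $s\geq s_0$, where $s_0$ is a large constant, and let $\bar\phi$ be its mean. The Sobolev inequality in six dimensions and the Poincar\'e inequality give $\int(V+s^{-2})|\phi-\bar\phi|^2\lesssim\int|\nabla\phi|^2$. The integral of $V$ over the cubes is $\gtrsim s^3$. Hence the energy of $\phi$ is $\gtrsim s^3\bar\phi^2+s^{-2}\int|\phi-\bar\phi|^2\gtrsim s^{-6}\int\phi^2$.

Now let $B$ be a cube of side $\mu^{-1/2}$ containing $N_B\geq4$ particles. Divide it into as many equal cubes of side at least $s_0$ as possible, but at most $N_B/4$. Any distribution of the particles among them contains $N_B/6$ disjoint triples, each in one small cube. The Neumann energy in $B$ is therefore at least
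\begin{equation}\label{eq:neu}
cN_B\min\{(N_B/|B|)^2,1\}.
\end{equation}
The same bound in $\Lambda$ shows that the minimizing $N$ exists.

Let $0\leq\chi\leq1$ equal one on $B$ and vanish outside $3B$, with $|\nabla\chi|^2\lesssim\mu$. Put $G=\chi(x_1)(1+\sum_i\chi(x_i))^n$. By the choice of $N$, $E_N-E_{N-j}\leq j\mu$ for $j\geq1$. Therefore
\[
\int|\nabla_{x_1}(G\Psi_N)|^2+\int\Big(\sum_{T\ni1}V_T-\mu\Big)G^2\Psi_N^2\leq\langle G\Psi_N,(H_N-E_N)G\Psi_N\rangle=\int|\nabla G|^2\Psi_N^2 .
\]
We use $G^2|\nabla_{x_1}\Psi_N|^2\leq2|\nabla_{x_1}(G\Psi_N)|^2+2|\nabla G|^2\Psi_N^2$ and sum over the distinguished particle. We then apply \eqref{eq:neu} with the particles outside $B$ held fixed. This gives
\[
\nu\Big(\one_{N_B\geq4}\,N_B^{2n+1}\min\{(N_B/|B|)^2,1\}\Big)\lesssim\mu\,\nu\big(N_{3B}^{2n+1}\big)\lesssim\mu\,\nu\big(N_B^{2n+1}\big),
\]
where the last step uses translation invariance. For $C$ large and $\mu$ small, the part of the right side with $N_B>C\sqrt\mu|B|$ can be absorbed on the left. Hence $\|N_B\|_{2n+1}\lesssim\sqrt\mu|B|$.

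Finally, as in \cite{HO}, the eigenvalue equation and the inequality $H_{N-n}\geq E_N-n\mu$ imply $-\Delta\rho^{(n)}\leq2n\mu\rho^{(n)}$. By H\"older's inequality,
\[
\rho^{(n)}\leq e^{2n}e^{\Delta/\mu}\rho^{(n)}\leq e^{2n}\Big\|\sum_{x\in X}p_{1/\mu}(x)\Big\|_n^n\lesssim\mu^{n/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $L=\rho^{-6}$. To pass between this torus and infinite volume, let $0\leq\chi\leq1$ be supported in a cube of side $L-R_0$, equal to one except in a boundary layer of unit width, and with bounded gradient. Geometric localization \cite{Le} associates with any state a mixed state on Fock space whose $n$-particle density matrices are the original ones multiplied on both sides by $\chi^{\otimes n}$. We apply it to a translation invariant state on a torus of side at least $L$, with density $\rho$ and energy per unit volume $\cE$. Since $V\geq0$, the result is a Dirichlet state in the cube with
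\begin{equation}\label{eq:loc}
\text{energy}\leq\cE L^3+CL^2,\qquad\text{mean particle number}=\rho L^3+O(L^2).
\end{equation}

\emph{Upper bound.} Copies of the cube placed with period $L$ do not interact. So any Dirichlet state of $N$ particles in the cube has energy at least $L^3e(N/L^3)$. We apply \eqref{eq:loc} to the state \eqref{eq:trial}. Since $e$ is convex and non-negative with $e(0)=0$, it is Lipschitz near zero, and Jensen's inequality gives $e(\rho)\leq\cE(\Psi)+O(\rho^6)$. By Proposition \ref{prop:up}, and since $K$ is arbitrary, $e(\rho)\leq e_*(\rho)+o(\rho^5)$.

\emph{Lower bound.} Let $\mu=e_*'(\rho)\sim\rho^2$. We apply \eqref{eq:loc} to the ground states at density $\rho$ on a sequence of growing tori, and regard the results as states on $\Lambda$. This gives
\begin{equation}\label{eq:gc}
e(\rho)-\mu\rho\geq L^{-3}\min_N(E_N-\mu N)-O(\rho^6).
\end{equation}
Let $N$ be a minimizer, and let $\tilde\rho=N/L^3$. The constant trial function shows that $L^{-3}(E_N-\mu N)\leq-c\mu^{3/2}$. Since $E_N\geq0$, this implies $\tilde\rho\gtrsim\rho$. Lemma \ref{lm:corr} then gives $\tilde\rho\sim\rho$ and $\rho^{(n)}\lesssim\tilde\rho^{\,n}$ for $n\leq k_0$.

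Define $\Theta_M$ with $\tilde\rho$ in place of $\rho$. By Lemma \ref{lm:good}, the normalized multiple of $\Theta_M\Psi_N$ is admissible at density $\tilde\rho$. Its energy exceeds $E_N$ by at most $2\int|\nabla\Theta_M|^2\Psi_N^2=O(\rho^{50})$. Proposition \ref{prop:low} yields
\[
L^{-3}(E_N-\mu N)\geq e_*(\tilde\rho)-\mu\tilde\rho-o(\rho^5)\geq e_*(\rho)-\mu\rho-o(\rho^5),
\]
because $e_*$ is convex near zero. Inserting this in \eqref{eq:gc} completes the proof.
\end{proof}

\appendix

\section{Properties of few-body scattering equations}\label{app}

Here we justify the definition \eqref{eq:bn} and prove Lemma \ref{lm:scat}. Translation invariant functions of $n$ points are functions on the hyperplane $\sum_ix_i=0$, of dimension $3n-3$. There $h_n^{-1}$ has a symmetric kernel, which lies between zero and the free one, $C|x-x'|^{5-3n}$. Most integrals below are estimated by dyadic summation, using that the set $\{r\leq s,\ d\leq s'\}$ has measure $\lesssim s^{3(n-3)}s'^{\,6}$. We fix a smooth $\chi$ with values in $[0,1]$, equal to one on $[0,1]$ and to zero on $[2,\infty)$. We put $R_n=R|\log\rho|^{n-2}$ and $\langle x\rangle=1+|x|$.

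\begin{proof}[Proof of Lemma \ref{lm:scat}]
\emph{Step 1: three particles.} The function $P_t$ is the heat kernel in the six relative coordinates. Let $\Gamma_t=\int_t^\infty P_{t'}\,dt'$, so that $\Gamma_0$ is the Green function, homogeneous of degree $-4$. The Feynman-Kac formula and Jensen's inequality give $0<c\leq f_n\leq1$. We have $1-f_3=\Gamma_0*(Vf_3)$, and the dipole moment of $Vf_3$ vanishes by permutation symmetry. Hence $|\nabla^j(u_3+b_3\Gamma_0)|\lesssim r^{-6-j}$ for large $r$. We define
\[
v_3=\chi(r/R_3)(u_3+b_3\Gamma_\tau)=u_3+b_3\Gamma_\tau-e_3 .
\]
For $j\leq2$,
\begin{equation}\label{eq:v3}
|\nabla^je_3|\lesssim(R+r)^{-6-j},\qquad|\nabla^j(v_3-u_3)|\lesssim(R+r)^{-4-j}.
\end{equation}
Part i) for $n=3$ follows, since $v_3+b_3\int_{\ell^2}^\tau P_t\,dt=u_3+b_3\Gamma_{\ell^2}-e_3$. From $V=\Delta u_3+|\nabla u_3|^2$ we get
\[
U_3=b_3P_\tau+\Delta e_3+\big(|\nabla u_3|^2-|\nabla v_3|^2\big).
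\]
We take $U_3'=\Delta e_3$, which has integral zero. The last term has $L^1$ norm $O(R^{-4})$. We also note that $|U_3|\lesssim R^{-5}$.

\emph{Step 2: four and five particles.} Let $n\in\{4,5\}$, and suppose that $v_j$ has been defined for $j<n$. With sums over proper subsets of $[n]$, put
\[
F_n^0=\exp\sum_Sv_S,\qquad W_n=-\sum_{S\cup S'=[n]}\nabla v_S\cdot\nabla v_{S'},\qquad\sigma_n=W_nF_n^0,\qquad w_n=-h_n^{-1}\sigma_n .
\]
We define $v_n$ by
\begin{equation}\label{eq:vn}
F_n=F_n^0e^{v_n}=F_n^0+\chi_nw_n,\qquad\chi_n=\chi(d/\ell)\,\chi(r/R_n).
\end{equation}
We carry out the same construction without cutoffs, starting from $u_3$ and with $\chi_n=1$, and mark those objects by a bar. We claim that in both cases $F_n\geq c>0$ and
\begin{equation}\label{eq:dec}
|W_n|\lesssim r^{-6}d^{-4},\qquad|w_n|+|v_n|+d\,|\nabla w_n|+d\,|\nabla v_n|\lesssim r^{-6}d^{3-n}.
\end{equation}

Call $S$ small if $r_S\leq cr$, with $c$ a small constant. Two sets in a term of $W_n$ intersect, so they cannot both be small. If neither is small, the term is $O(r^{-10})$. If $S$ is small and $|S'|=4$, it is $O(d^{-5}r^{-6})$, by \eqref{eq:dec} for $n=4$. It remains to fix a small $S$ and to sum over all triples $S'$. In $\nabla_iv_{S'}$, $i\in S\cap S'$, we move the points of $S\cap S'$ to one fixed point of $S$. The error is $O(r_Sr^{-6})$, and the resulting vector is independent of $i$ and $S'$. Every $i\in S$ occurs equally often, and $\sum_{i\in S}\nabla_iv_S=0$. So the main term vanishes, and the sum is $\lesssim r^{-6}r_S|\nabla v_S|\lesssim r^{-6}d^{-4}$. This proves the bound on $W_n$.

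To bound $w_n(x)$, we integrate the free Green function against $r^{-6}r_T^{-4}$, for each triple $T$. The regions where $r(x')$ is much smaller or much larger than $r(x)$ give $O(r^{-n-3})$. In the remaining region we take out the factor $r^{-6}$ and integrate over the directions on which $r_T$ does not depend. This leaves a six-dimensional convolution of $|y|^{-4}$ with $\langle y\rangle^{-4}$, which is $O(r_T^{-2})$. Hence $|w_n|\lesssim r^{-6}d^{3-n}$. The bound on $\nabla w_n$ follows from the interior estimate on balls of radius $\sim d$ for the equation $\Delta w_n=\sigma_n+\sum_TV_Tw_n$; note that the last term vanishes unless $d\lesssim1$. The equation also gives uniform local $C^{1,1/2}$ bounds.

Without cutoffs, $h_n\bar F_n=0$ and $|\bar F_n-1|\lesssim d^{-4}$. Therefore $\bar F_n=e^{-th_n}\bar F_n\to f_n$ as $t\to\infty$. Thus $\bar F_n=f_n\geq c$ and $\bar v_n=u_n$. With cutoffs, dominated convergence and the bounds above show that $F_n^0$ and $w_n$ converge to their barred versions as $\rho\to0$, uniformly and locally in $C^1$. So $F_n=(1-\chi_n)F_n^0+\chi_n(F_n^0+w_n)\geq c$ for small $\rho$, and $v_n\to u_n$ in the same sense. The bounds on $v_n$ follow from \eqref{eq:vn}. This proves \eqref{eq:dec} and part i).

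\emph{Step 3: the potentials $U_4$ and $U_5$.} We have $h_nF_n^0=(W_n+\sum_SU_S)F_n^0$ and $h_nF_n=(U_n+\sum_SU_S)F_n$, again with sums over proper subsets. Therefore
\begin{equation}\label{eq:res}
U_nF_n=(1-\chi_n)\sigma_n-2\nabla\chi_n\cdot\nabla w_n-w_n\Delta\chi_n-\chi_nw_n\sum_SU_S .
\end{equation}
On the support of $\sigma_n$ we have $\chi(r/R_n)=1$. So the first term, and all terms in which $\chi(d/\ell)$ is differentiated, are $\lesssim r^{-6}d^{1-n}\one_{d\geq\ell}$. We put them into $U_n'$.

The terms in which only $\chi(r/R_n)$ is differentiated are $\lesssim r^{-7}d^{2-n}$, and are supported where $r\sim R_n$ and $d\leq2\ell$. For $n=4$, their $L^1$ norm is $\prec\ell^4/R^4=o(\rho)$. For $n=5$, the part with $d\geq\sqrt\ell$ is $\lesssim r^{-6}\ell^{-4}$, since $R\geq\ell^{5/2}$, and we put it into $U_5'$. The other part has $L^1$ norm $\prec\ell^{3/2}/R=o(1)$.

In the last term of \eqref{eq:res}, $\int|\chi_nw_n|\prec\ell^{2(n-3)}$. Moreover $|U_S|\lesssim\ell^{-9}$, by Step 1 and by the case $n=4$. So this term has $L^1$ norm $\prec\ell^{-5}=o(\rho)$. This proves ii) for $n=4,5$.

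\emph{Step 4: their integrals.} By Green's formula,
\[
\int(U_n-W_n)F_nF_n^0=\int\big[F_n^0\,h_n(\chi_nw_n)-\chi_nw_n\,h_nF_n^0\big]=0 .
\]
Also $|F_nF_n^0-1|\lesssim d^{-4}$ and $\int|U_n'|d^{-4}\prec\ell^{2n-12}$. Hence
\begin{equation}\label{eq:UW}
\int U_n'=\int W_nF_n^0F_n+o(\rho^{5-n}).
\end{equation}

Let $n=5$. For two triples with one common point, say $T=\{1,2,3\}$ and $T'=\{1,4,5\}$, we have $\int\nabla v_T\cdot\nabla v_{T'}\,e^{2v_T+2v_{T'}}=0$, because $\int\nabla_1e^{2v_T}dx_2dx_3=0$. After subtracting these terms, the integral in \eqref{eq:UW} has the form \eqref{eq:bn}. To pass to the limit we need an integrable majorant.

By \eqref{eq:dec}, $|\nabla v_4|\lesssim r^{-6}d^{-2}$. For four points, $\int r^{-6}d^{-2}dx_4\lesssim r_{123}^{-5}$, and $\int r_{123}^{-5}dx_3\lesssim\langle x_1-x_2\rangle^{-2}$. These bounds are square integrable in six and three dimensions, respectively. This covers all terms with $|S\cap S'|\geq2$, for $n=4$ as well. The subtracted terms are bounded by sums of $r_T^{-5}r_{T'}^{-5}r_{T''}^{-4}$ with $T''\neq T,T'$. Up to symmetry there are two cases. For $T''=\{1,2,4\}$, integration over $x_3,x_5$ leaves at most $C\langle x_1-x_2\rangle^{-4}\langle x_1-x_4\rangle^{-4}$. For $T''=\{2,4,5\}$, integration over $x_3,x_4,x_5$ leaves at most $C\langle x_1-x_2\rangle^{-5}$. Thus \eqref{eq:bn} converges absolutely, and $\int U_5'\to b_5$.

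For $n=4$ we need a rate. Dropping the index, we write
\[
\int WF^0F=\int W+\int W\big((F^0)^2-1\big)+\int\sigma w-\int\sigma(1-\chi_4)w ,
\]
and compare with the barred expression, which equals $b_4$. The last term is $O(\ell^{-8})$. By \eqref{eq:v3}, we have $|W-\bar W|\lesssim R^{-5}d^{-5}$ and $|F^0-\bar F^0|\lesssim R^{-4}$, and hence $|\sigma-\bar\sigma|\lesssim R^{-4}d^{-4}$. Since $h_4^{-1}$ is symmetric,
\[
\int\sigma w-\int\bar\sigma\bar w=\int(\sigma-\bar\sigma)(w+\bar w)=O(R^{-4}).
\]
For the second term we use these differences where $r\leq R$, and the bound $r^{-6}d^{-8}$ where $r>R$. It changes by $O(R^{-2})$.

For the first term, let $\tilde v(x)=\int v_3(x,0,y)\,dy$, and use the tilde likewise for other functions. There are twelve ordered pairs of triples, each sharing two points, so $\int W=-24\int|\nabla\tilde v|^2$. We have $\nabla\tilde v=\nabla\tilde u+b_3\nabla\tilde\Gamma_\tau+O((R+|x|)^{-4})$. The function $\tilde\Gamma_\tau$ has Fourier transform $q/(2k^2)$, and $|\tilde u+b_3\tilde\Gamma_0|\lesssim|x|^{-1}\langle x\rangle^{-2}$. Consequently
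\[
\begin{split}
\int\big(|\nabla\tilde v|^2-|\nabla\tilde u|^2\big)&=b_3\int\tilde u\,p_{2\tau}+b_3^2\int|\nabla\tilde\Gamma_\tau|^2+O(R^{-3})\\
&=b_3^2\int\frac{q^2-2q}{4k^2}\dk+O(R^{-2}).
\end{split}
\]
All errors are $o(\rho)$, and iii) follows.

\emph{Step 5: six or more particles.} We bound $\rho^n\int|\nabla v_S\cdot\nabla v_{S'}|$ for $n=|S\cup S'|\geq6$. The $L^1$ norms of $\nabla v_3$, $\nabla v_4$, $\nabla v_5$ are $\prec R$, $\ell$, $\ell^3$, respectively.

Suppose first that $|S\cap S'|\geq2$. The integral of $|\nabla v_4|$ or $|\nabla v_5|$ with at least two points fixed is $\prec1$. This gives $O_\prec(\rho^6R)$ if one of the sets has at most four points, and $O_\prec(\rho^7\ell^3)$ for two five-point sets with $n\geq7$. For two five-point sets sharing four points, integrating out one point gives $O_\prec(r_{S\cap S'}^{-3})$. The term is then $\prec\rho^6\int|\nabla v_5|d^{-3}\prec\rho^6$.

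Suppose next that $|S\cap S'|=1$. Then the integral is at most the product of the $L^1$ norms. For sets of sizes $(5,3)$, $(4,4)$, $(5,4)$, $(5,5)$ we obtain, in the sense of $\prec$,
\[
\rho^7R\ell^3=\sqrt\eps\,\rho^5,\qquad\rho^7\ell^2,\qquad\rho^8\ell^4,\qquad\rho^9\ell^6 .
\]
For sizes $(4,3)$, we first sum over the common point $i\in S$ and use $\sum_{i\in S}\nabla_iv_S=0$. Since
\[
\int|\nabla_1v_3(x_i,y,y')-\nabla_1v_3(x_j,y,y')|\,dy\,dy'\prec r_S\qquad(i,j\in S),
\]
this group contributes $\prec\rho^6\int r|\nabla v_4|\lesssim\rho^6\ell^2$. All these bounds are $o(\rho^5)$, which completes the proof of ii).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein. The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound. arXiv:2603.13084. See arXiv:2609.25314 for general potentials.
\bibitem{BCOPS} G. Basti, S. Cenatiempo, A. Olgiati, G. Pasqualetti, B. Schlein. A second order upper bound for the ground state energy of a hard-sphere gas in the Gross-Pitaevskii regime. \emph{Commun. Math. Phys.} 399 (2023).
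\bibitem{BCS} G. Basti, S. Cenatiempo, B. Schlein. A new second-order upper bound for the ground state energy of dilute Bose gases. \emph{Forum Math. Sigma} 9 (2021).
\bibitem{BZ} N. N. Bogoliubov, D. N. Zubarev. The wave function of the lowest state of a system of interacting Bose particles. \emph{Sov. Phys. JETP} 1 (1955).
\bibitem{Br} M. Brooks. Second order energy expansion of Bose gases with three-body interactions. Preprint (2024).
\bibitem{Ch} S. Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Relat. Fields} 138 (2007).
\bibitem{Dy} F. J. Dyson. Ground-state energy of a hard-sphere gas. \emph{Phys. Rev.} 106 (1957).
\bibitem{FGJMO} S. Fournais, T. Girardot, L. Junge, L. Morin, M. Olivieri. The ground state energy of a two-dimensional Bose gas. \emph{Commun. Math. Phys.} 405 (2024).
\bibitem{FS1} S. Fournais, J. P. Solovej. The energy of dilute Bose gases. \emph{Ann. of Math.} 192 (2020).
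\bibitem{FS2} S. Fournais, J. P. Solovej. The energy of dilute Bose gases II: the general case. \emph{Invent. Math.} 232 (2023).
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Commun. Math. Phys.} 118 (1988).
\bibitem{HO} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof. ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules. \emph{Phys. Rev. A} 16 (1977).
\bibitem{JV} L. Junge, F. L. A. Visconti. Ground state energy of a dilute Bose gas with three-body hard-core interactions. Preprint (2024).
\bibitem{LHY} T. D. Lee, K. Huang, C. N. Yang. Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties. \emph{Phys. Rev.} 106 (1957).
\bibitem{Le} M. Lewin. Geometric methods for nonlinear many-body quantum systems. \emph{J. Funct. Anal.} 260 (2011).
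\bibitem{LSY} E. H. Lieb, R. Seiringer, J. Yngvason. Bosons in a trap: a rigorous derivation of the Gross-Pitaevskii energy functional. \emph{Phys. Rev. A} 61 (2000).
\bibitem{LY} E. H. Lieb, J. Yngvason. Ground state energy of the low density Bose gas. \emph{Phys. Rev. Lett.} 80 (1998).
\bibitem{NRT1} P. T. Nam, J. Ricaud, A. Triay. The condensation of a trapped dilute Bose gas with three-body interactions. \emph{Probab. Math. Phys.} 4 (2023).
\bibitem{NRT2} P. T. Nam, J. Ricaud, A. Triay. Ground state energy of the low density Bose gas with three-body interactions. \emph{J. Math. Phys.} 63 (2022).
\bibitem{NRT3} P. T. Nam, J. Ricaud, A. Triay. Dilute Bose gas with three-body interaction: recent results and open questions. \emph{J. Math. Phys.} 63 (2022).
\bibitem{NZ} X. X. Nguyen, H. Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.} 88 (1979).
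\bibitem{RC} L. Reatto, G. V. Chester. Phonons and the properties of a Bose system. \emph{Phys. Rev.} 155 (1967).
\bibitem{Ru} D. Ruelle. \emph{Statistical Mechanics: Rigorous Results}. Benjamin, 1969.
\bibitem{SSV} R. Schilling, R. Song, Z. Vondra\v cek. \emph{Bernstein Functions: Theory and Applications}. 2nd ed., de Gruyter, 2012.
\bibitem{YY} H.-T. Yau, J. Yin. The second order upper bound for the ground energy of a Bose gas. \emph{J. Stat. Phys.} 136 (2009).
\end{thebibliography}

\end{document}
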